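\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.02in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator*{\avg}{avg}

\title{A Flow Criterion for the Quenched Invariance Principle\\ in Dynamic Random Environments}
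\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise the irreducible, space-time ergodic dynamic random conductance models of finite mean on $\Z^d$ that satisfy the quenched invariance principle: they are those that carry stationary flows of finite energy in $d$ independent directions. No ellipticity, mixing or reversibility of the environment is assumed. We deduce that the quenched invariance principle is stable under bounded perturbations of the conductances. We also show that it implies a local limit theorem, the Erd\H{o}s--Taylor law for collisions when $d=2$, and finiteness of the total collision time when $d\geq3$.
\end{abstract}

\section{Introduction}

A random walk in a random environment satisfies the \textbf{quenched invariance principle} if, in almost every environment, it converges under diffusive rescaling to a non-degenerate Brownian motion. For static ergodic conductances of finite mean, the averaged version of this property has been understood since the work of Kipnis and Varadhan \cite{KV} and De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. The limit always exists, and it is non-degenerate exactly when the network carries stationary divergence-free flows of finite energy in $d$ independent directions. Quenched theorems for general ergodic conductances have been proved under moment conditions on the conductances and their reciprocals; see \cite{Bsurvey,ADS,BS}.

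Criteria in terms of flows, whose prototype is Lyons' criterion for transience \cite{Lyons}, have two virtues. They can be checked by exhibiting a test object, and they are insensitive to bounded changes of the conductances. They usually come from Thomson's principle, and hence from reversibility. For capacities of non-reversible chains there are substitutes in which a flow and a function appear together \cite{GL,LMS}, and our criterion will have this form.

This paper concerns \emph{dynamic} random conductance models, in which the walk crosses the edge $e$ at a rate $\eta_t(e)$ that depends on time. Here the quenched invariance principle was proved by Andres \cite{Andres} under uniform ellipticity and mixing, and by Andres, Chiarini, Deuschel and Slowik \cite{ACDS} when $\eta\in L^p$ and $1/\eta\in L^q$ for $p$ and $q$ large in terms of $d$. Local limit theorems hold under similar conditions \cite{ACS}. Biskup and Rodriguez \cite{BR}, building on work of Mourrat and Otto \cite{MO}, treated bounded conductances that may vanish, provided that the time an edge needs to accumulate unit conductance has more than $4d$ moments. Weaker conditions suffice when $d=1$ \cite{B1d,BP}. Each of these hypotheses limits the degeneracy of every single edge, and none of them is necessary. Halberstam and Hutchcroft \cite{HH} worked without any such hypothesis. They proved that two walks on $\Z^2$ collide infinitely often if the environment is a strongly reversible Markov process with a second moment, or if the backward walk satisfies an invariance principle. Our aim is to determine, in their setting of general stationary environments, exactly when the invariance principle holds, and then to count the collisions.

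We need a few definitions, which are made precise in Section~\ref{sec:flows}. All environments are stationary and ergodic under space-time shifts. An edge is \textbf{active} if $\int_\R\eta_t(e)\dd t>0$, and $\eta$ is \textbf{irreducible} if the active edges almost surely connect all of $\Z^d$. We write $\eta_j(x,t)=\eta_t(\{x,x+e_j\})$, and use $\nabla$ and $\dv$ for the lattice gradient and divergence. A \textbf{flow} is a pair $(\phi,J)$, consisting of a \emph{charge} $\phi:\Z^d\times\R\to\R$ with stationary increments and a stationary \emph{current} $J:\Z^d\times\R\to\R^d$, such that
\[
\partial_t\phi+\dv J=0.
\]
It has \textbf{finite energy} if, with the convention $0/0=0$,
\[
\E\sum_{j=1}^d\Bigl(\frac{J_j^2}{\eta_j}+\eta_j(\nabla_j\phi)^2\Bigr)<\infty,
\]
and its \textbf{mean} is $\E J\in\R^d$. We do not require Ohm's law to hold, nor $\nabla\phi$ to be integrable. Finally, $X$ is the walk started from the origin at time zero, $\pr^\eta$ is its law given the environment, and $\pr$ is the annealed law.

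\begin{theorem}\label{thm:main}
Let $d\geq1$ and let $\eta$ be an irreducible, stationary, ergodic environment on $\Z^d$ with $\E\eta_0(e)<\infty$ for every edge $e$. The following are equivalent.
\begin{enumerate}[leftmargin=1.3cm]
\item[\emph{(D1)}:] $\limsup_{t\to\infty}t^{-1}\E[(\xi\cdot X_t)^2]>0$ for every non-zero $\xi\in\R^d$.
\item[\emph{(D2)}:] The means of the flows of finite energy span $\R^d$.
\item[\emph{(D3)}:] There is a deterministic positive definite matrix $\Sigma$ such that, almost surely, $(n^{-1/2}X_{nt})_{t\geq0}$ converges in law under $\pr^\eta$ to Brownian motion with covariance $\Sigma$.
\item[\emph{(D4)}:] There is a deterministic positive definite matrix $\Sigma$ such that, almost surely,
\[
\lim_{t\to\infty}\sum_{x\in\Z^d}\bigl|\pr^\eta(X_t=x)-\gamma_t(x)\bigr|=0,
\]
where $\gamma_t$ is the centred Gaussian density with covariance $t\S\!\!\!\!\phantom{\S}\Sigma$.
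\end{enumerate}
\end{theorem}

We call an environment \textbf{diffusive} if it satisfies the hypotheses of the theorem and these four conditions. For the simplest example, if the reciprocals of the conductances are integrable then the constant flows $(0,e_j)$ verify (D2). The assumption of finite mean cannot be dropped, by an example of Barlow, Burdzy and Tim\'ar \cite{BBT}. The limit in (D4) cannot be upgraded to a uniform local limit theorem, even for bounded static conductances \cite{BBHK}. We make no claim about scaling limits when (D1) fails.

The flows of finite energy do not change when the conductances are multiplied by bounded factors. We therefore obtain the following, which is not apparent from any of (D1), (D3) or (D4).

\begin{corollary}[Stability]\label{cor:stable}
Let $\eta$ and $\eta'$ be jointly stationary and ergodic environments with $C^{-1}\eta\leq\eta'\leq C\eta$ for a constant $C$. Suppose that $\eta$ is irreducible and has finite mean. Then $\eta$ satisfies the quenched invariance principle if and only if $\eta'$ does.
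\end{corollary}

Since a flow may avoid the bad edges, the criterion also applies with no control on how long an edge stays closed. Say that $\eta$ is \textbf{finitely dependent} if there is a $k$ such that its restrictions to $\R\times A$ and $\R\times B$ are independent whenever the edge sets $A$ and $B$ are at distance more than $k$.

\begin{corollary}\label{cor:iid}
Let $d\geq2$. Every stationary, finitely dependent environment of finite mean in which all edges are almost surely active is diffusive.
\end{corollary}

This includes dynamical percolation in which the edges follow independent copies of an arbitrary stationary process that is almost surely not identically zero.

\medskip
\noindent\textbf{Consequences for collisions.}
Let $Y$ be a second walk from the origin, conditionally independent of $X$ given $\eta$, and let $L_t=\int_0^t\one(X_s=Y_s)\dd s$. The next theorem extends the law of Erd\H{o}s and Taylor \cite{ET} to every diffusive planar environment, and so makes the conclusion of \cite{HH} quantitative for these environments. It also shows that in two dimensions the invariance principle can be read off from the collisions.

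\begin{theorem}\label{thm:collisions}
Let $\eta$ be an irreducible, stationary, ergodic environment of finite mean on $\Z^d$.
\begin{enumerate}
\item If $d=2$ and $\eta$ is diffusive, put $\kappa=(4\pi\sqrt{\det\Sigma})^{-1}$. Then, almost surely, $\E^\eta L_t\sim\kappa\log t$, and $L_t/(\kappa\log t)$ converges in law under $\pr^\eta$ to an exponential random variable of mean one.
\item If $d=2$ and $\eta$ is not diffusive, then $\E^\eta L_t/\log t\to\infty$ in probability.
\item If $d\geq3$ and $\eta$ is diffusive, then $L_\infty<\infty$ almost surely.
\end{enumerate}
\end{theorem}

\noindent\textbf{Method and outline.}
The main difficulty is that the energy of a flow does not control $\nabla\phi$ on closed edges, so that neither a Sobolev inequality nor the ergodic theorem can be applied to $\phi$. In Section~\ref{sec:flows} we prove that, under (D2), the charges nevertheless grow linearly in measure. We first show that their complex exponentials approximately solve a kinetic equation. Velocity averaging \cite{GLPS,PS} then shows that at each large scale the charges, unless they are very large, are close to an affine map whose slope is determined up to an antisymmetric matrix. This matrix could still drift slowly from scale to scale. We exclude this using Korn's inequality and a stopping-time construction in the style of David and Semmes \cite{DS}. From linear growth we deduce an isoperimetric inequality and a bound on the heat kernel, valid on a set of space-time points of high density. Section~\ref{sec:proof} derives the results above from these estimates, using that the walk spends most of its time in any such set.

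\section{Stationary Environments and Flows}\label{sec:flows}

We work on a standard probability space $(\Omega,\pr)$ with a jointly measurable, measure-preserving, ergodic action $(\tau_z)$ of $\Z^d\times\R$. A random field $F$ is \textbf{stationary} if $F(z+z')=F(z')\circ\tau_z$, and has \textbf{stationary increments} if $F(z+z')-F(z)=F(z')\circ\tau_z$. An \textbf{environment} is a stationary field $\eta=(\eta_1,\ldots,\eta_d)$ with non-negative entries. \emph{From now on $\eta$ is irreducible and has finite mean.} Charges are required to be locally absolutely continuous in time. Given an event $A$, we write $z\in A$ to mean that $\tau_z\omega\in A$.

Put $\nabla_jf(x)=f(x+e_j)-f(x)$ and $\dv F(x)=\sum_j(F_j(x)-F_j(x-e_j))$. The generator of the walk is $\cL f=\dv(\eta\nabla f)$, and $\mu(x,t)$ denotes the total conductance at $x$. Writing $(g^+F)_j(x)=g(x+e_j)F_j(x)$, we have the product rule
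\begin{equation}\label{eq:product}
g\dv F=\dv(g^+F)-\nabla g\cdot F.
\end{equation}

\noindent\textbf{The walk.}
Attach to each edge a Poisson clock of intensity $\eta_t(e)\dd t$. The walk through $(x,s)$ follows the rings forwards and backwards in time, and we denote its law by $\pr^\eta_{x,s}$. It does not explode \cite[Proposition 2.1]{HH}. The rings in any time interval permute the vertices, so that
\begin{equation}\label{eq:reverse}
\text{the measure }\textstyle\sum_x\pr^\eta_{x,s}\text{ on doubly-infinite paths does not depend on }s.
\end{equation}
In particular the transition matrices are doubly stochastic, and the annealed law of the environment and the path as seen from $(X_t,t)$ does not depend on $t$.

By Poincar\'e recurrence, an active edge accumulates infinite conductance on $[0,\infty)$. Hence, almost surely, $\pr^\eta(X_t=x)>0$ for each $x$ and all large $t$, and for $x=0$ and all $t$. An invariant set for the Markov process $\tau_{X_t,t}\omega$ is therefore invariant under time shifts and then under space shifts, so this process is ergodic. Thus, for every integrable stationary field $F$,
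\begin{equation}\label{eq:ergodic}
\frac1t\int_0^tF(X_s,s)\dd s\to\E F\qquad\text{almost surely.}
\end{equation}

\noindent\textbf{Cylinders and maximal functions.}
We extend functions on $\Z^d\times\R$ to $\R^{d+1}$ by $F(x,t)=F(\lfloor x\rfloor,t)$, and write $\partial=(\partial_1,\ldots,\partial_d)$ for the continuum gradient. Matrices carry the Euclidean norm, and $\sym$ denotes the symmetric part. Let $B(x,r)=x+[-r,r]^d$, and for $K\geq1$ let
\[
Q_K((x,t),r)=B(x,r)\times[t-Kr^2,t+Kr^2],\qquad Q=Q_1.
\]
We write $\avg_VF$ for the average of $F$ over $V$. If $F\geq0$ is a field on $\R^{d+1}$ that is stationary under $\Z^d\times\R$, its \emph{mean} is $\E\int_{[0,1]^{d+1}}F$. The maximal ergodic theorem states that
\begin{equation}\label{eq:maximal}
\pr\Bigl(\sup_{r\geq1}\avg_{Q_K(0,r)}F>a\Bigr)\leq\frac Ca\,\E\int_{[0,1]^{d+1}}F.
\end{equation}
The constant comes from Vitali's covering lemma, and depends on $d$ but not on $K$. The same inequality holds for averages over the boxes $B(0,r)\cap\Z^d$ at a fixed time.

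\subsection{Harmonic flows}

A flow is \textbf{harmonic} if $J=\eta\nabla\phi$, so that $(\partial_t+\cL)\phi=0$. The next proposition shows that (D1) implies (D2), and that the flows may then be taken to be harmonic. Its first claim is an instance of the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{proposition}\label{prop:harmonic}
There is a constant $C$ such that $\E|X_t|^2\leq Ct$ for all $t\geq0$. If $\xi\in\R^d$ satisfies $\limsup_{t\to\infty}t^{-1}\E[(\xi\cdot X_t)^2]>0$, then there is a harmonic flow of finite energy with $\xi\cdot\E J>0$.
\end{proposition}

\begin{proof}
For stationary vector fields put $\langle F,F'\rangle=2\E\sum_j\eta_jF_jF_j'$ and $\|F\|^2=\langle F,F\rangle$. Let $U_t=\xi\cdot X_t$ and $A_t=\int_0^t[\cL(\xi\cdot x)](X_s,s)\dd s$. Then $U-A$ is a martingale with $\E(U_t-A_t)^2=t\|\xi\|^2$. Seen from $(X_t,t)$, the variable $-(U_t+A_t)$ is the corresponding martingale for the backward walk, so it has the same second moment. Hence $U_t,A_t\in L^2$ and $\E U_tA_t=0$, which gives
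\begin{equation}\label{eq:variance}
\E U_t^2=\E[U_t(U_t-A_t)]\leq t\|\xi\|^2.
\end{equation}

For $t\leq T$ let $h_T(x,t)=\E^\eta_{x,t}[\xi\cdot X_T]$. The quenched expected number of jumps between two integer times is almost surely finite, and the walk has positive probability to stay still. Thus $h_T(x,t)$ is locally bounded in $(x,t,T)$, and conditioning on the first jump gives $(\partial_t+\cL)h_T=0$. Define
\[
\phi_n(x,t)=\frac1n\int_t^{t+n}h_T(x,t)\dd T,\qquad f_n(x,t)=\frac{h_{t+n}(x,t)-\xi\cdot x}{n}.
\]
Then $(\partial_t+\cL)\phi_n=f_n$, the fields $\phi_n-\xi\cdot x$ and $f_n$ are stationary, and $\E f_n^2\leq\|\xi\|^2/n$. The martingale $h_n(X_t,t)$ ends at $U_n$. Both it and $U-A$ have finite variation, so their brackets are sums over jumps. Using stationarity, \eqref{eq:variance} and Jensen's inequality, we obtain
\[
\E U_n^2=\int_0^n\langle\nabla h_s(\cdot,0),\xi\rangle\dd s=n\langle\nabla\phi_n,\xi\rangle,\qquad
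\E U_n^2\geq\int_0^n\|\nabla h_s(\cdot,0)\|^2\dd s\geq n\|\nabla\phi_n\|^2.
\]
Along a suitable sequence, $\nabla\phi_n$ therefore converges weakly to some $F$ with $\langle F,\xi\rangle>0$.

By Mazur's lemma we may pass to convex combinations, still denoted $(\phi_n,f_n)$, for which $\|\nabla\phi_n-F\|$ and $\E|f_n|$ are summable. Almost surely, $\eta\nabla\phi_n\to\eta F$ and $f_n\to0$ in $L^1_{\rm loc}$. By the equation, $\phi_n(x,t)-\phi_n(x,0)$ converges locally uniformly. On an active edge, $\int_I\eta\nabla\phi_n\dd t$ converges for an interval $I$ with $\int_I\eta\dd t>0$, and so $\nabla\phi_n$ converges on that edge at time zero. By irreducibility, $\phi_n-\phi_n(0,0)$ converges locally uniformly to a field $\phi$. This field has stationary increments and satisfies $\eta\nabla\phi=\eta F$ and $(\partial_t+\cL)\phi=0$. Finally, $2\xi\cdot\E[\eta\nabla\phi]=\langle F,\xi\rangle>0$.
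\end{proof}

\subsection{Rigidity via velocity averaging}

\emph{For the rest of Section~\ref{sec:flows} we assume} (D2). Taking linear combinations, we obtain $d$ flows of finite energy with means $e_1,\ldots,e_d$. We collect their charges into an $\R^d$-valued field $\Phi$, and their currents in direction $j$ into an $\R^d$-valued field $J_j$. Thus $\partial_t\Phi+\dv J=0$ and $\E J_j=e_j$. By Cauchy--Schwarz, the matrix
\[
S=\E\sum_j\nabla_j\Phi\,J_j^{\mathsf T}
\]
is well defined. The goal of this subsection and the next is the following.

\begin{proposition}[Linear growth]\label{prop:linear}
There is a deterministic matrix $P$, with $P-S$ antisymmetric, such that almost surely $r^{-1}\Phi(rx,r^2t)\to Px$ locally in measure on $\R^{d+1}$ as $r\to\infty$.
\end{proposition}

We start with a deterministic lemma. A \textbf{rigid map} is an affine map $\ell:\R^d\to\R^d$ whose slope $\partial\ell$ is antisymmetric. A sequence of distributions on an open set $U\subseteq\R^{d+1}$ is \textbf{negligible} if it has the form $\partial_ta^n_0+\sum_j\partial_ja^n_j+b^n$, where $a^n_0,\ldots,a^n_d,b^n\to0$ in $L^1_{\rm loc}(U)$. For $\theta\in\R^d$ let
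\[
\cT_\theta=\partial_t+i\,\theta\cdot\partial.
\]
The first part of the lemma is a version of Allard's strong constancy lemma \cite{Allard}; see also \cite{DPR} for this use of weak-type estimates. The compactness in the second part is a velocity averaging argument \cite{GLPS,PS}.

\begin{lemma}\label{lem:rigid}\leavevmode
\begin{enumerate}
\item Let $W_n$ be uniformly bounded functions on a connected open set $U\subseteq\R^{d+1}$ whose first derivatives are all negligible. Then a subsequence converges to a constant in $L^2_{\rm loc}(U)$.
\item Let $\psi_n:\R^{d+1}\to\R^d$ be measurable, and suppose that $\cT_\theta e^{i\theta\cdot\psi_n}$ is negligible for every $\theta$. Then either $|\psi_n|\to\infty$ almost everywhere along a subsequence, or $\psi_n(x,t)\to\ell(x)$ almost everywhere along a subsequence, for some rigid map $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cT$ be a homogeneous first-order operator with constant coefficients and symbol $m$. Suppose that $|g_n|\leq1$ and that $\cT g_n$ is negligible on $U$. We claim that, for $\zeta\in C_c^\infty(U)$,
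\begin{equation}\label{eq:multiplier}
\limsup_{n\to\infty}\int_{|k|>N}\frac{|m(k)|^2}{1+|k|^2}\,|\widehat{\zeta g_n}(k)|^2\dd k\leq\frac{\|\cT\zeta\|_2^2}{N^2}.
\end{equation}
Let $\Lambda=(1-\Delta)^{-1/2}$ on $\R^{d+1}$ and put
\[
v_n=\Lambda(\zeta\cT g_n)=\Lambda\cT(\zeta g_n)-\Lambda(g_n\cT\zeta).
\]
By the Mikhlin multiplier theorem \cite{Grafakos}, the operators $\Lambda$, $\Lambda\partial_t$ and $\Lambda\partial_j$ are of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$. The second expression for $v_n$ shows that it is bounded in $L^{3/2}\cap L^4$. The first expression and the weak-type bound, applied after mollification, show that $v_n\to0$ in measure. Hence $v_n\to0$ in $L^2$, and \eqref{eq:multiplier} follows from Plancherel's theorem.

For the first part, sum \eqref{eq:multiplier} over the $d+1$ derivatives. It follows that $\zeta W_n$ is precompact in $L^2$, and every limit of $W_n$ has vanishing derivatives.

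For the second part, let $\alpha\in C_c^\infty(\R^d)$ and $f(y)=\int e^{i\theta\cdot y}\alpha(\theta)\dd\theta$. Write $k=(k',k_0)$, so that the symbol of $\cT_\theta$ satisfies $|m_\theta(k)|^2=k_0^2+(\theta\cdot k')^2$. For $k\neq0$ and $\beta\leq1/2$, the set of $\theta\in\operatorname{supp}\alpha$ with $|m_\theta(k)|\leq\beta|k|$ has measure at most $C\beta$. Split the integral over $\theta$ into this set and its complement, and apply Cauchy--Schwarz to each piece. By \eqref{eq:multiplier} and the reverse Fatou lemma,
\[
\limsup_{n\to\infty}\int_{|k|>N}|\widehat{\zeta f(\psi_n)}|^2\dd k\leq C\beta+\frac{C}{\beta^2N^2}\qquad(N\geq1),
\]
where $C$ depends on $\alpha$ and $\zeta$. Thus $f(\psi_n)$ is precompact in $L^2_{\rm loc}$. Such functions $f$ are dense in $C_0(\R^d)$. Along a subsequence, $\psi_n$ therefore converges almost everywhere to a function $\psi$ with values in $\R^d\cup\{\infty\}$.

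Let $g_\theta=e^{i\theta\cdot\psi}\one(\psi\neq\infty)$. Integrating the hypothesis against $\alpha$ shows that $\partial_t[f(\psi_n)]+\sum_j\partial_j[(\partial_jf)(\psi_n)]\to0$ as a distribution. Since $f$ and its derivatives vanish at infinity, we get $\int\alpha(\theta)\cT_\theta g_\theta\dd\theta=0$. By continuity, $\cT_\theta g_\theta=0$ for every $\theta$. After mollification, $g_\theta(x+s\theta,t)$ is thus a bounded entire function of $t+is$. By Liouville's theorem, $g_\theta$ is invariant under translations in time and in the direction $\theta$.

Taking absolute values, we see that $\{\psi=\infty\}$ is invariant under all translations, and so is null or conull. Suppose that it is null. Then $\psi$ does not depend on time, and taking $\theta$ to be the rational multiples of $x-y$ gives
\[
(x-y)\cdot(\psi(x)-\psi(y))=0\qquad\text{for almost every }(x,y).
\]
Choose affinely independent points $y_0,\ldots,y_d$ for each of which this holds for almost every $x$. Subtracting the equations shows that each $(y_j-y_0)\cdot\psi(x)$ is affine in $x$. Hence $\psi$ is affine, and the display shows that its slope is antisymmetric.
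\end{proof}

We next verify the hypothesis of this lemma for the charges. For later use we allow an additional factor $W$. Say that a function $W$ on $\Z^d\times I$, locally absolutely continuous in time, has \textbf{energy density at most} $\cD\in L^1_{\rm loc}$ if
\[
\partial_tW+\dv q=f\qquad\text{for some $q$ and $f$ with}\qquad|f|+\sum_j\Bigl(\frac{q_j^2}{\eta_j}+\eta_j(\nabla_jW)^2\Bigr)\leq\cD.
\]

\begin{lemma}\label{lem:kinetic}
Let $\chi=\Phi-Px$, where $P-S$ is antisymmetric. For every $\eps>0$ there are $N\geq1$ and a stationary field $\cE\geq0$ of mean at most $\eps$ for which the following holds almost surely. If $0<|\theta|\leq1/N$, and $|W|\leq1$ has energy density at most $\cD$, then
\[
\cT_\theta(We^{i\theta\cdot\chi})=\partial_ta_0+\sum_{j=1}^d\partial_ja_j+b
\]
at times further than $N$ from the complement of $I$, where
\[
|a_0(z)|+\sum_{j=1}^d\frac{|a_j(z)|}{|\theta|}+\frac{|b(z)|}{|\theta|^2}\leq\cE(z)+\frac{N}{|\theta|^2}\int_{z+[-N,N]^{d+1}}\cD.
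\]
\end{lemma}

\begin{proof}
The stationary field $\Xi=1+\sum_j(\eta_j+\eta_j|\nabla_j\chi|^2+|J_j|^2/\eta_j)$ is integrable, and dominates $|J_j|$ and $|J_j||\nabla_j\chi|$. The field $\Gamma=\sum_j\nabla_j\chi\,J_j^{\mathsf T}$ has antisymmetric mean $S-P$. Let $g=e^{i\theta\cdot\chi}$, $h=Wg$ and $J^\theta_j=\theta\cdot J_j$. By \eqref{eq:product},
\[
\partial_th+i\dv(h^+J^\theta)=iW\,\nabla g\cdot J^\theta-\dv(g^+q)+f',\qquad f'=gf+\nabla g\cdot q+i(g^+\nabla W)\cdot J^\theta.
\]
Here $|q|\leq\sqrt{\Xi\cD}$ and $|f'|\leq\cD+2|\theta|\sqrt{\Xi\cD}$.

Let $\nu$ be the uniform law on $[0,m]^{d+1}$, where $m\geq1$, and let $\nu_j$ be its convolution with the uniform law on the segment $[0,e_j]$. Then $\nu*\dv F=\sum_j\partial_j(\nu_j*F_j)$. Convolving the last equation with $\nu$ gives the required identity, with
\[
a_0=h-\nu*h,\qquad a_j=i\theta_jh-\nu_j*(ih^+J^\theta+g^+q)_j,\qquad b=\nu*(iW\,\nabla g\cdot J^\theta+f').
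\]
Fix $z$, let $V=z+[-m-3,m+3]^{d+1}$, and use bars for averages over $V$. Put $\sigma=1\wedge N^{-1}\osc_V\chi$. On $V$ we have $|h-h(z)|\leq2\sigma+\osc_VW$. At the points that enter the convolutions we have $\nabla_jg=ig\,\theta\cdot\nabla_j\chi\,(1+O(\sigma))$. Replacing $h$ by $h(z)$ inside the convolutions, we find that the quantity to be estimated is at most
\begin{equation}\label{eq:errors}
\cE_0+C\bar\Xi\,(\sigma+\osc_VW)+C|\theta|^{-1}(\bar\Xi\bar\cD)^{1/2}+C|\theta|^{-2}\bar\cD,
\end{equation}
where $C=C(d)$ and $\cE_0=\sum_j|\nu_j*J_j-e_j|+|\sym(\nu*\Gamma)|$. By the mean ergodic theorem we may fix $m$ so that $\cE_0$ has mean at most $\eps/2$.

It remains to bound $\osc_VW$. Connect the sites of $V$ by finitely many active edges. Take a time interval, containing that of $V$, in which each of these edges has positive integrated conductance. On such an edge, the supremum of $|\nabla W|$ over the interval is at most its $\eta$-weighted average plus the total variation of $W$ at the two endpoints. Using Cauchy--Schwarz and $\osc_VW\leq2$, we obtain a finite stationary field $Z$, not depending on $W$, such that
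\[
\osc_VW\leq Z\Bigl(\int_{z+[-Z,Z]^{d+1}}\cD\Bigr)^{1/2}.
\]
Let $N\geq M\geq m+3$, and let $\cD_N$ be the integral of $\cD$ over $z+[-N,N]^{d+1}$. Then $\bar\cD\leq\cD_N$, and
\[
\bar\Xi\osc_VW\leq2\bar\Xi\,\one(\bar\Xi+Z>M)+\frac1M+M^5\cD_N,\qquad
\frac{(\bar\Xi\bar\cD)^{1/2}}{|\theta|}\leq\frac{\bar\Xi}M+\frac{M\cD_N}{|\theta|^2}.
\]
By \eqref{eq:errors} we may take $\cE=\cE_0+C\bar\Xi\,(\sigma+M^{-1}+\one(\bar\Xi+Z>M))$, provided that $N\geq CM^5$. By dominated convergence, its mean is at most $\eps$ if first $M$ and then $N$ is large.
\end{proof}

\subsection{Linear growth via Korn's inequality}

In this subsection $\chi=\Phi-Sx$, constants $C$ and $c$ depend only on $d$, and cylinders are centred at time zero. We introduce a parameter $K\geq1$. Dividing $\chi$ by $K$ and stretching time by the same factor will not affect any of the estimates, and this freedom will allow us to start an induction on scales.

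A rigid map $\ell$ \textbf{$\delta$-fits} at $(x,r)$ if $|K^{-1}\chi(y,t)-\ell(y)|\leq\delta r$ on a proportion at least $1-\delta$ of $Q_K((x,0),r)$. Suppose that $\ell$ and $\ell'$ $\delta$-fit at $(x,r)$ and $(x',r')$ respectively, where $r\leq r'\leq10r$ and $x\in B(x',r')$. If $\delta$ is small, then $|\ell-\ell'|\leq11\delta r$ on half of a cube of side $r$ contained in both boxes. Since $\ell-\ell'$ is affine,
\begin{equation}\label{eq:compare}
|\partial\ell-\partial\ell'|\leq C\delta\qquad\text{and}\qquad|\ell-\ell'|\leq C\delta r\text{ on }B(x,r).
\end{equation}

Call $(y,s)$ \emph{near} $(x,r)$ if $y\in B(x,10r)$ and $r/10\leq s\leq10r$. A site $x$ is \textbf{$(\delta,R)$-regular} if the following holds for every $r\geq R$: whenever a rigid map with $|\partial\ell|\leq2$ $\frac12$-fits at some pair near $(x,r)$, there is a single rigid map that $\delta$-fits at all pairs near $(x,r)$.

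\begin{lemma}\label{lem:regular}
For each $\delta>0$, the probability that the origin is $(\delta,R)$-regular tends to one as $R\to\infty$, uniformly in $K\geq1$.
\end{lemma}

\begin{proof}
Let $N_n$ and $\cE_n$ be given by Lemma~\ref{lem:kinetic} with $\eps=n^{-2}$. By \eqref{eq:maximal}, for each $K$, with probability at least $1-C/n$ the averages of $\cE_n$ over $Q_K(0,r)$ are at most $1/n$ for all $r\geq1$. We claim that the origin is $(\delta,nN_n)$-regular on this event, for all $K$, once $n$ is large.

If not, then for infinitely many $n$ there is a counterexample, consisting of some $K_n$, a realisation in the event, a radius $r_n\geq nN_n$ and a rigid map $\ell_n$. Put
\[
\psi_n(x,t)=r_n^{-1}\bigl(K_n^{-1}\chi(r_nx,K_nr_n^2t)-\ell_n(0)\bigr).
\]
Fix $\vartheta\neq0$ and apply Lemma~\ref{lem:kinetic} with $W=1$, $\cD=0$ and $\theta=\vartheta/(K_nr_n)$. In the rescaled variables,
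\[
\cT_\vartheta e^{i\vartheta\cdot\psi_n}=c_n\Bigl(\partial_ta_0+\sum_j\partial_j(K_nr_na_j)+K_nr_n^2b\Bigr)
\]
for a constant $c_n$ of modulus one. The functions on the right are bounded by $\cE_n$, $|\vartheta|\cE_n$ and $|\vartheta|^2\cE_n/K_n$ respectively, so this sequence is negligible. Since $\ell_n$ $\frac12$-fits, $|\psi_n|\leq C$ on a subset of measure at least $c$ of a fixed compact set. By Lemma~\ref{lem:rigid}, a subsequence of $\psi_n$ converges locally in measure to a rigid map. Undoing the scaling gives a rigid map that $\delta$-fits at all pairs near $(0,r_n)$, which is a contradiction.
\end{proof}

At a regular site the slope changes little from one scale to the next. The following deterministic lemma shows that, at most sites, these changes do not accumulate.

\begin{lemma}\label{lem:korn}
Let $\alpha\in(0,1)$, let $\delta$ be sufficiently small in terms of $\alpha$ and $d$, and let $n\geq R\geq10$ be integers. Suppose that the origin, and all but a proportion $\sqrt\delta$ of the sites of $B(0,2n)$, are $(\delta,R)$-regular. Suppose that a rigid map $\ell$ with $|\partial\ell|\leq1$ $\delta$-fits at $(0,n)$. Then, for all but a proportion $\alpha$ of the sites $y\in B(0,n)$, some rigid map with slope within $\alpha$ of $\partial\ell$ $\delta$-fits at $(y,R)$.
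\end{lemma}

\begin{proof}
Consider pairs $(w,r)$ with $w\in\Z^d\cap B(0,4n)$ and $r\in\Z\cap[R,2n]$. Call such a pair \emph{flat} if some rigid map with slope within $\alpha$ of $\partial\ell$ $\delta$-fits there. Since the origin is regular, one rigid map $\ell'$ $\delta$-fits at every pair with $r\geq n/10$. By \eqref{eq:compare} we have $|\partial\ell'-\partial\ell|\leq C\delta$, so these pairs are flat. Define
\[
\rho(y)=\max\Bigl\{R,\ \|y\|_\infty-2n,\ \max_{(w,r)\text{ not flat}}\bigl(r+1-\|y-w\|_\infty\bigr)\Bigr\}.
\]
This function is $1$-Lipschitz for $\|\cdot\|_\infty$. It is at most $n$ on $B(0,3n)$ and at most $2n$ on $B(0,4n)$. For every site $w\in B(0,4n)$ the pair $(w,\rho(w))$ is flat, since otherwise $\rho(w)\geq\rho(w)+1$. Let $\ell_w$ be a rigid map witnessing this, with $\ell_w=\ell'$ whenever $\rho(w)\geq n/10$. We glue these maps together by setting, for $y\in B(0,3n)$,
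\[
v(y)=\frac{\sum_w\varphi_w(y)\ell_w(y)}{\sum_w\varphi_w(y)},\qquad\varphi_w(y)=\bigl(\tfrac12\rho(w)-\|y-w\|_\infty\bigr)_+.
\]
If $\varphi_w(y)>0$ then $\frac23\rho(y)\leq\rho(w)\leq2\rho(y)$. Hence at most $C\rho(y)^d$ terms are non-zero, and \eqref{eq:compare} applies to any two of them. The sites within distance $\rho(y)/6$ of $y$ contribute at least $c\rho(y)^{d+1}$ to the denominator. Differentiating $v-\ell_w$ therefore gives
\begin{equation}\label{eq:glue}
|\partial v(y)-\partial\ell_w|\leq C\delta\qquad\text{for almost every $y$ with }\varphi_w(y)>0.
\end{equation}
In particular $|\sym\partial v|\leq C\delta$. Moreover $v=\ell'$ where $\|y\|_\infty\geq5n/2$. Korn's first inequality states that $\int|\partial f|^2\leq2\int|\sym\partial f|^2$ for compactly supported Lipschitz $f:\R^d\to\R^d$. Applied to $v-\ell'$, it gives
\begin{equation}\label{eq:korn}
\int_{B(0,3n)}|\partial v-\partial\ell'|^2\leq C\delta^2n^d.
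\end{equation}

It suffices to count the sites $y\in B(0,n)$ with $\rho(y)>R$. For such a site, $\rho(y)=r+1-\|y-w\|_\infty$ for some pair $(w,r)$ that is not flat. Then $y\in B(w,r)\subseteq B(0,2n)$, and the Lipschitz property forces $\rho(w)=r+1$. Suppose that $B(w,r/2)$ contains a regular site. Since $\ell_w$ $\delta$-fits at $(w,r+1)$, some rigid map $\delta$-fits at $(w,r)$. Its slope is within $C\delta$ of $\partial\ell_w$ by \eqref{eq:compare}, and is not within $\alpha$ of $\partial\ell$. By \eqref{eq:glue}, $|\partial v-\partial\ell'|\geq\alpha/2$ almost everywhere on $B(w,r/2)$.

Thus each of the boxes $B(w,r/2)$ either contains no regular site or satisfies this lower bound. By Vitali's covering lemma and \eqref{eq:korn}, the boxes $B(w,r)$ cover at most $C(\sqrt\delta+\delta^2\alpha^{-2})n^d$ sites. This is at most $\alpha n^d$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
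\emph{Step 1: The slopes are bounded.}
Since $\partial_t\chi=-\dv J$ is integrable, $\chi(x,t)/t$ converges almost surely as $|t|\to\infty$ by Birkhoff's theorem. The limit does not depend on $x$, because the law of $\chi(x,t)-\chi(0,t)$ does not depend on $t$. It is therefore shift-invariant, and equals its mean, which is zero. It follows that for fixed $\delta$ and $R$, the zero map $\delta$-fits at $(0,R)$ with probability tending to one as $K\to\infty$.

Take $\alpha=1/10$ and a small $\delta$. Call a site $y$ \emph{good} if it is $(\delta,R)$-regular and a constant map $\delta$-fits at $(y,R)$. Choose first $R$, using Lemma~\ref{lem:regular}, and then $K$, so that each site is good with probability at least $1-\delta$. We keep this $K$ for the rest of the proof. By the maximal inequality, with positive probability every box centred at the origin, including $\{0\}$, has a proportion at least $1-\sqrt\delta$ of good sites.

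On this event we claim that, for each integer $n\geq R$, a rigid map with slope of norm at most $1/2$ $\delta$-fits at $(0,n)$. This is clear for $n=R$. If it holds for $n-1$, then by regularity and \eqref{eq:compare} some rigid map $\ell$ with $|\partial\ell|\leq1$ $\delta$-fits at $(0,n)$. The conclusion of Lemma~\ref{lem:korn} then holds at some good site $y$. Comparing with the constant map at $(y,R)$ gives $|\partial\ell|\leq\alpha+C\delta\leq1/2$, which completes the induction.

By ergodicity, almost every realisation has a translate in this event. So, almost surely, for all large $n$ a rigid map with slope of norm at most $1/2$ $2\delta$-fits at $(0,n)$. By Lemma~\ref{lem:regular} and \eqref{eq:compare}, we may therefore choose, measurably, rigid maps $\ell_n$ with $|\partial\ell_n|\leq1$ that $\delta_n$-fit at $(0,n)$, where $\delta_n\to0$ almost surely.

\emph{Step 2: The slopes converge.}
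Let $\alpha\in(0,1)$ be arbitrary and let $\delta\leq\alpha^2$ be small enough for Lemma~\ref{lem:korn}. Now call $y$ good if it is $(\delta,R)$-regular and $\delta_R\circ\tau_{y,0}\leq\delta$. For large $R$ each site is good with probability at least $1-\delta$. With probability at least $1-C\alpha$, every centred box then has a proportion at least $1-\sqrt\delta$ of good sites. On this event, Lemma~\ref{lem:korn} and \eqref{eq:compare} show that for all large $n$ we have $|\partial\ell_n-\partial\ell_R\circ\tau_{y,0}|\leq C\alpha$ for all but a proportion $2\alpha$ of the sites $y\in B(0,n)$. Since the slopes are bounded,
\[
\Bigl|\partial\ell_n-\avg_{y\in B(0,n)\cap\Z^d}\partial\ell_R\circ\tau_{y,0}\Bigr|\leq C\alpha.
\]
The average converges almost surely by the ergodic theorem for $\Z^d$. As $\alpha$ was arbitrary, $\partial\ell_n$ converges almost surely to an antisymmetric matrix $A$.

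By \eqref{eq:compare} we have $|\ell_{n'}(0)-\ell_n(0)|=o(n)$ uniformly for $n\leq n'\leq2n$. Summing over dyadic scales gives $\ell_n(0)=o(n)$. Hence $r^{-1}\chi(rx,r^2t)\to KAx$ locally in measure. This identifies $A$ as a shift-invariant random variable, so it is constant, and we take $P=S+KA$.
\end{proof}

\subsection{Heat kernel bounds via isoperimetry}

Write $p(x,t)=\pr^\eta(X_t=x)$ and $\pi_t=p(X_t,t)$. Subsets of $\Z^d\times\R$ are measured by the product of counting measure and Lebesgue measure. The heat kernel may be very large at exceptional points, but the next proposition shows that it obeys the Euclidean weak-type bound on a set of high density.

\begin{proposition}\label{prop:kernel}
For each $\eps>0$ there are an event $G$ with $\pr(G)\geq1-\eps$ and a constant $C$ such that, almost surely, for all $\lambda>0$ and $s\geq0$,
\[
\bigl|\{(x,t)\in G:\ t\geq s+C\lambda^{-2/d},\ p(x,t)\geq\lambda\}\bigr|\leq C\lambda^{-1-2/d}\,\E^\eta[1\wedge(\pi_s/\lambda)].
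\]
\end{proposition}

The proof combines truncated energies, as in \cite{BG}, with a pointwise maximal function estimate, as in \cite{Haj}. For a non-negative solution of $\partial_tu=\cL u$, put $v=u\wedge4$ and
\[
\cD_u(x,t)=\sum_{y\sim x}\eta_t(\{x,y\})\bigl(u(y,t)-u(x,t)\bigr)\bigl(v(y,t)-v(x,t)\bigr).
\]
Suppose that $u$ is a constant multiple of $p$. Almost surely, $\sum_xp\mu$ is locally integrable in time. We may therefore differentiate $\sum_x\int_0^{u(x,t)}(a\wedge4)\dd a$ term by term and sum by parts. The derivative is $-\frac12\sum_x\cD_u$, so that
\begin{equation}\label{eq:energy}
\int_s^\infty\sum_x\cD_u(x,t)\dd t\leq8\sum_xu(x,s)\bigl(1\wedge u(x,s)\bigr).
\end{equation}
The other input is an isoperimetric lemma of De Giorgi type.

\begin{lemma}\label{lem:iso}
For each $\delta>0$ there are $R\geq1$, $\beta>0$ and an event of probability at least $1-\delta$ on which the following holds. Let $r\geq R$, let $u\geq0$ solve $\partial_tu=\cL u$ for $|t|<4r^2$, and let $0\leq a<b\leq3$. If each of $\{u\leq a\}$ and $\{u\geq b\}$ fills a proportion at least $\delta$ of $Q(0,r)$, then
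\[
\avg_{Q(0,2r)}\cD_u\geq\beta(b-a)^2r^{-2}.
\]
\end{lemma}

\begin{proof}
Let $F$ increase smoothly from $0$ on $(-\infty,a]$ to $1$ on $[b,\infty)$, with $|F^{(k)}|\leq C(b-a)^{-k}$ for $k=1,2$. Put $W=F(u)=F(v)$. By \eqref{eq:product},
\[
\partial_tW=\dv\bigl(F'(v)^+\eta\nabla v\bigr)-\nabla F'(v)\cdot\eta\nabla v+F'(v)\cL(u-v).
\]
The last term vanishes unless $u(x)\leq3$. In that case $0\leq\cL(u-v)(x)\leq\cD_u(x)$, because $v(y)-v(x)\geq1$ whenever $u(y)>4$. Since also $(\nabla_jv)^2\leq\nabla_ju\,\nabla_jv$, the function $W$ has energy density at most $C(b-a)^{-2}\cD_u$.

Let $\chi=\Phi-Px$ with $P$ as in Proposition~\ref{prop:linear}. Take $N_n$ and $\cE_n$ from Lemma~\ref{lem:kinetic} with $\eps=n^{-2}$. We can choose $R_n\geq nN_n$ so that, with probability at least $1-C/n$, both $\cE_n$ and $1\wedge(|\chi|/r)$ have average at most $1/n$ over $Q(0,2r)$ for every $r\geq R_n$. Put $\beta_n=1/(nN_n^{d+2})$.

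If the lemma were false, then for every large $n$ this event would contain a counterexample with $\beta=\beta_n$ and some $r_n\geq R_n$. Let $W_n(x,t)=W(r_nx,r_n^2t)$ and $\psi_n(x,t)=r_n^{-1}\chi(r_nx,r_n^2t)$. For $\vartheta=\pm e_j$, Lemma~\ref{lem:kinetic} with $\theta=\vartheta/r_n$ shows that $\cT_\vartheta(W_ne^{i\vartheta\cdot\psi_n})$ is negligible on the interior of $Q(0,3/2)$. As $\psi_n\to0$ in measure there, $\cT_\vartheta W_n$ is negligible too, and hence so are all first derivatives of $W_n$. By Lemma~\ref{lem:rigid}, a subsequence of $W_n$ converges to a constant in $L^2(Q(0,1))$. This is impossible, since $W_n$ takes each of the values $0$ and $1$ on a proportion at least $\delta$ of this cylinder.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Apply Lemma~\ref{lem:iso} with $\delta=2^{-d-3}\wedge(\eps/2)$. For $T>R^2$ and $c\in(0,1)$, let $G$ be the event that $(0,T)$ belongs to the event of that lemma and that $p\geq c$ throughout $Q((0,T),R)$. By irreducibility, $\pr(G)\geq1-\eps$ if $T$ is large and then $c$ is small.

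Let $u=3p/(c\lambda)$, let $z$ be a point of the set to be estimated, and let $z'=z+(0,T)$. By the Markov property, $u\geq3$ on $Q(z',R)$. Let $r_k=2^kR$, and let $m_k$ be a median of $u\wedge3$ on $Q(z',r_k)$, so that $m_0=3$. At each time $u$ has total mass $3/(c\lambda)$. By Markov's inequality there is therefore a $k_*\geq1$ with $r_{k_*}\leq C\lambda^{-1/d}$ and $m_{k_*}\leq1$. If the constant in the proposition is large enough, then $Q(z',2r_{k_*})$ lies after time $s$.

Let $\mathcal M(z')=\sup_{r\geq1}\avg_{Q(z',r)}[\cD_u\one(t\geq s)]$. For $1\leq k\leq k_*$ with $m_k\neq m_{k-1}$, apply Lemma~\ref{lem:iso} in $Q(z',r_k)$ with $\{a,b\}=\{m_{k-1},m_k\}$. This is allowed because $Q(z',r_{k-1})$ fills a proportion $2^{-d-2}$ of that cylinder. We obtain
\[
2\leq\sum_{k=1}^{k_*}|m_k-m_{k-1}|\leq C\sum_{k=1}^{k_*}r_k\,\mathcal M(z')^{1/2}\leq C\lambda^{-1/d}\mathcal M(z')^{1/2}.
\]
By the Hardy--Littlewood maximal inequality, the set of such $z'$ has measure at most $C\lambda^{-2/d}\int_s^\infty\sum_x\cD_u\dd t$. The claim follows from \eqref{eq:energy}.
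\end{proof}

\begin{corollary}\label{cor:tail}
There are a constant $C$ and events $\cG_t$, which almost surely hold for all large $t$, such that almost surely
\[
\pr^\eta\bigl(\cG_t,\ \pi_t\geq Mt^{-d/2}\bigr)\leq CM^{-1/(d+1)}\qquad\text{for all }t>0\text{ and }M\geq1.
\]
\end{corollary}

\begin{proof}
Take $G$ with $\pr(G)\geq3/4$. Let $\cG_t$ be the event that $(X_s,s)\in G$ for at least half of the times $s\in[0,t]$. It holds for all large $t$ by \eqref{eq:ergodic}. Apply Proposition~\ref{prop:kernel} with $s=0$, bounding the probability by one at times before $C\lambda^{-2/d}$. This gives
\[
\int_0^\infty\pr^\eta\bigl((X_s,s)\in G,\ \lambda\leq\pi_s<2\lambda\bigr)\dd s\leq C\lambda^{-2/d}.
\]
By summing over dyadic levels we may drop the condition $\pi_s<2\lambda$. Also, $\E^\eta[\pi_t/\pi_s]\leq1$ for $s\leq t$, since the transition matrices are doubly stochastic. On the event in the statement, at least half of the times $s\leq t$ satisfy either $\pi_t/\pi_s\geq\sqrt M$, or both $(X_s,s)\in G$ and $\pi_s\geq\sqrt M\,t^{-d/2}$. Its probability is thus at most $2M^{-1/2}+CM^{-1/d}$.
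\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

This section contains the proofs of Theorem~\ref{thm:main}, its corollaries and Theorem~\ref{thm:collisions}. Linear growth will show that the walk is close to a martingale at most times. To rule out short excursions at the remaining times we use the following form of the Lyons--Zheng argument \cite{LZ}.

\begin{lemma}\label{lem:LZ}
For $0\leq s<s'\leq t$, $a,V>0$ and $\Lambda\geq1$,
\[
\pr^\eta\Bigl(\sup_{r\in[s,s']}\|X_r-X_s\|_\infty\geq2a,\ \int_s^{s'}\mu(X_r,r)\dd r\leq V,\ \pi_s\leq\Lambda\pi_t\Bigr)\leq4d\Lambda\exp\Bigl(-\frac{a^2}{4(V+a)}\Bigr).
\]
\end{lemma}

\begin{proof}
Fix a coordinate $j$, let $b_r=[\cL x_j](X_r,r)$, and for $r\in[s,s']$ put
\[
M_r=X^j_r-X^j_s-\int_s^rb,\qquad M'_r=X^j_r-X^j_{s'}-\int_r^{s'}b.
\]
Then $2(X^j_r-X^j_s)=M_r+M'_r-M'_s$. On the event in question, $\sup|M|\geq a$ or $\sup|M'|\geq a$ for some $j$.

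The process $M$ is a martingale with jumps of size one. Hence $\exp(\beta M_r-\beta^2\int_s^r\mu)$ is a supermartingale for $|\beta|\leq1$, where $\mu$ is evaluated along the path. Taking $\beta=\pm a/(2(V+a))$ shows that $\{\sup|M|\geq a,\ \int_s^{s'}\mu\leq V\}$ has probability at most $2\exp(-a^2/(4(V+a)))$. Let $E$ be the corresponding event for $M'$. It obeys the same bound under each $\pr^\eta_{y,t}$, since $M'$ is a martingale for the backward walk. By \eqref{eq:reverse},
\[
\pr^\eta(E,\ \pi_s\leq\Lambda\pi_t)\leq\Lambda\sum_x\E^\eta_{x,s}[p(X_t,t)\one_E]=\Lambda\sum_yp(y,t)\,\pr^\eta_{y,t}(E).
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of (D3) and (D4) implies (D1) by Fatou's lemma, and (D1) implies (D2) by Proposition~\ref{prop:harmonic}.

\medskip\noindent\emph{(D2) implies (D1).}
Suppose that (D1) fails. Since $\E|X_t|^2\leq Ct$, there are deterministic sets $A_t$, each the intersection of a slab with a ball, such that
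\begin{equation}\label{eq:slab}
|A_t|=o(t^{d/2})\qquad\text{and}\qquad\pr(X_t\in A_t)\to1.
\end{equation}
As $\pr(X_t\in A_t,\ \pi_t\leq Mt^{-d/2})\leq Mt^{-d/2}|A_t|$, it follows that $t^{d/2}\pi_t\to\infty$ in probability. Under (D2) this contradicts Corollary~\ref{cor:tail}.

\medskip\noindent\emph{(D1) implies (D3).}
By Proposition~\ref{prop:harmonic} we may build $\Phi$ from harmonic flows. Then $S=\E\sum_j\eta_j\nabla_j\Phi\,\nabla_j\Phi^{\mathsf T}$. If $\xi\cdot S\xi=0$, then $\xi\cdot J_j=0$ almost surely and so $\xi_j=0$ for all $j$. Thus $S$ is positive definite, and the matrix $P$ of Proposition~\ref{prop:linear} is invertible. Put $\Psi=P^{-1}\Phi$ and $\Sigma=2P^{-1}S(P^{-1})^{\mathsf T}$.

The process $Z_t=\Psi(X_t,t)$ is a square-integrable martingale. By \eqref{eq:ergodic}, $t^{-1}\langle Z\rangle_t\to\Sigma$ almost surely. The same ergodic theorem, applied to the energy carried by large gradients, gives the Lindeberg condition. By the martingale functional central limit theorem \cite[Theorem 5.1]{Helland}, $n^{-1/2}Z_{nt}$ converges under $\pr^\eta$ to Brownian motion with covariance $\Sigma$, almost surely. From now on we fix a typical environment.

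Let $\psi=\Psi-x$. For $\delta<2^{-d-2}$, let $H_{\delta,R}$ be the event that, for every $r\geq R$, $|\psi|\leq\delta r$ on a proportion at least $1-\delta$ of $Q(0,r)$. By Proposition~\ref{prop:linear}, these events increase to an almost sure event as $R\to\infty$. Suppose that $(0,0)$ and $(x,t)$ both belong to $H_{\delta,R}$, where $0\leq t\leq n$ and $n\geq R^2$. Their cylinders of radius $r=\sqrt n\vee\|x\|_\infty$ overlap in a proportion at least $2^{-d-1}$. So some point $z$ satisfies both $|\psi(z)|\leq\delta r$ and $|\psi(z)-\psi(x,t)|\leq\delta r$. Hence $|\psi(x,t)|\leq2\delta r$, and therefore
\[
|\psi(x,t)|\leq4\delta\bigl(\sqrt n+|\Psi(x,t)|\bigr).
\]
By \eqref{eq:ergodic}, the walk spends an asymptotic proportion $\pr(H_{\delta,R})$ of its time in $H_{\delta,R}$. Letting $n\to\infty$, then $R\to\infty$ and then $\delta\to0$, we conclude that
\begin{equation}\label{eq:close}
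\frac1n\int_0^n1\wedge\frac{|X_t-Z_t|}{\sqrt n}\dd t\to0\qquad\text{in $\pr^\eta$-probability.}
\end{equation}

It remains to control the modulus of continuity of $X$. Fix $\eps>0$. By \eqref{eq:close} there are $M$ and times $t_n\in[n,2n]$ such that $\pr^\eta(|X_{t_n}|>M\sqrt n)\leq\eps/2$ for large $n$. Counting the sites in this ball shows that, for some $c\in(0,1)$, the event $F_n=\{\pi_{t_n}\geq cn^{-d/2}\}$ has probability at least $1-\eps$ for large $n$. Let $\bar\mu=\E\mu$. We claim that, whenever $1\leq hn\leq s\leq n-hn$,
\begin{equation}\label{eq:interval}
\pr^\eta\Bigl(\sup_{r\in[s,s+hn]}\|X_r-X_s\|_\infty\geq2h^{1/4}\sqrt n,\ \int_s^{s+hn}\mu(X_r,r)\dd r\leq4\bar\mu hn,\ \cG_s,\ F_n\Bigr)\leq Ch^2,
\end{equation}
where $C$ does not depend on $s$, $h$ or $n$. Indeed, by Corollary~\ref{cor:tail} we may assume, at a cost of $Ch^2$, that $\pi_s\leq h^{-2(d+1)}s^{-d/2}$. Then $\pi_s\leq\Lambda\pi_{t_n}$ with $\Lambda=c^{-1}h^{-3(d+1)}$. Since $h^{1/4}\sqrt n\geq h^{-1/4}$, Lemma~\ref{lem:LZ} bounds the remaining probability by $4d\Lambda\exp(-c'h^{-1/4})\leq Ch^2$.

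Choose $s_0\geq1$ so that, with probability at least $1-\eps$, for every $s\geq s_0$ the event $\cG_s$ holds and $\int_0^s\mu(X_r,r)\dd r\leq2\bar\mu s$. Fix an integer $m\geq2$. We apply \eqref{eq:interval} to two families of intervals:
\begin{itemize}
\item the intervals $[kn/m,(k+1)n/m]$ with $1\leq k<m$, for which the bound on the integral holds with probability tending to one by \eqref{eq:ergodic};
\item the intervals $[s,2s]$ with $s=2^{-k}n/m\geq s_0$ and $k\geq1$, which cover $[2s_0,n/m]$.
\end{itemize}
The error probabilities sum to at most $C/m$. With probability at least $1-2\eps-C/m-o(1)$, the oscillation of $X$ on every interval $[kn/m,(k+1)n/m]$ with $0\leq k<m$ is therefore at most $C(d)m^{-1/4}\sqrt n+2\sup_{t\leq2s_0}|X_t|$. Thus the processes $(n^{-1/2}X_{nt})_{t\leq1}$ are tight, with continuous limit points. Together with \eqref{eq:close}, this gives $n^{-1/2}\sup_{t\leq n}|X_t-Z_t|\to0$ in probability, and (D3) follows.

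\medskip\noindent\emph{(D1) implies (D4).}
Let $p_n(x,t)=n^{d/2}p(\sqrt n\,x,nt)$. We first show that
\begin{equation}\label{eq:spacetime}
p_n(x,t)\to\gamma_t(x)\qquad\text{in }L^1(\R^d\times[1/2,1]).
\end{equation}
Fix $M\geq1$ and let $u=n^{d/2}p/M$. By \eqref{eq:energy}, the total integral of $\cD_u$ is at most $8n^{d/2}$. Let $\delta=4^{-k}$. By \eqref{eq:maximal} and Borel--Cantelli, if $k$ is large then the event of Lemma~\ref{lem:iso} contains all but a proportion $\sqrt\delta$ of every $Q(0,r)$ with $r\geq1$.

Take $r=h\sqrt n$ with $h<1/4$, and let $n$ be large. Consider the lattice points $z$ of $B(0,M\sqrt n)\times[n/4,2n]$. All but a proportion $C_M(\sqrt\delta+h^2/(\beta\delta^2))$ of them belong to that event and satisfy $r^2\avg_{Q(z,2r)}\cD_u<\beta\delta^2$. At such a point, Lemma~\ref{lem:iso} shows that $u\wedge3$ is within $\delta$ of its median on all but a proportion $2\delta$ of $Q(z,r)$. Choose $\delta$ and then $h$ small, and average over $z$. It follows that, for large $n$, the function $p_n\wedge3M$ is as close as we please in $L^1(B(0,M/2)\times[1/2,1])$ to the function obtained by averaging it twice over cylinders of radius $h$. These averages are equicontinuous, so $p_n\wedge3M$ is precompact in this space. The mass above height $3M$ is small for large $M$ by Corollary~\ref{cor:tail}, and so is the mass outside $B(0,M/2)$ by (D3). Since (D3) also identifies the limit, \eqref{eq:spacetime} follows.

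Every sequence of values of $n$ now has a subsequence along which $p_n(\cdot,t)\to\gamma_t$ in $L^1$ for almost every $t\in[1/2,1]$. For such $t$ we have $\pi_{nt}/\gamma_{nt}(X_{nt})\to1$ in probability. Let $\mathsf B$ be the limiting Brownian motion. By double stochasticity, Jensen's inequality and (D3),
\[
\sum_y\bigl(p(y,n)-\gamma_n(y)\bigr)_+\leq\E^\eta\Bigl(1-\frac{\gamma_n(X_n)}{\pi_{nt}}\Bigr)_+\longrightarrow\E\Bigl(1-\frac{\gamma_1(\mathsf B_1)}{\gamma_t(\mathsf B_t)}\Bigr)_+.
\]
The right side tends to zero as $t\uparrow1$. Since $\sum_y\gamma_n(y)\to1$, this proves (D4).
\end{proof}

Corollary~\ref{cor:stable} follows by applying the theorem to $\eta$ and $\eta'$ on the same probability space. For Corollary~\ref{cor:iid} we construct flows by hand.

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
Finite dependence implies ergodicity. Let $\bar\eta(e)=\int_0^T\eta_t(e)\dd t$. Call $e$ \emph{open} if $\bar\eta(e)\geq1$ and $\bar\eta(e')\leq M$ for every edge $e'$ that meets $e$. The open edges form a finitely dependent percolation, whose marginals are close to one if first $T$ and then $M$ is large. By \cite{LSS} it then dominates a supercritical Bernoulli percolation. Averaging over translates makes the coupling translation-invariant.

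Supercritical Bernoulli percolation has positive effective conductivity \cite{DFGW,BB,MP}. That is, its open edges support translation-invariant, square-integrable, divergence-free vector fields whose means span $\R^d$, namely the gradients of the harmonic coordinates. Taking conditional expectations gives vector fields $I$ with the same properties that are functions of our percolation and are supported on its open edges.

For each such $I$ and $t\in[0,T]$, put $J^0=I\eta/\bar\eta$ and $\phi^0=-\int_0^t\dv J^0\dd s$, and set both to zero at other times. Since $\phi^0(\cdot,T)=-\dv I=0$, we have $\partial_t\phi^0+\dv J^0=0$ on all of $\R$. Moreover $|\phi^0(x,t)|\leq\sum_{e\ni x}|I(e)|$, and this vanishes unless every edge at $x$ has $\bar\eta\leq M$. Hence
\[
\E\int_0^T\sum_j\Bigl(\frac{(J^0_j)^2}{\eta_j}+\eta_j(\nabla_j\phi^0)^2\Bigr)\dd t\leq CM\,\E|I|^2.
\]
Define $J(x,t)=\int_\R J^0(x,t-s)\circ\tau_{0,s}\dd s$. Define $\phi$ in the same way, and subtract its value at $(0,0)$. This is a flow of mean $\E I$, and it has finite energy by Cauchy--Schwarz. Thus (D2) holds.
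\end{proof}

We turn to collisions. For an event $A$, let $L^A_t=\int_0^t\one(X_s=Y_s,\ (X_s,s)\in A)\dd s$. The next lemma says that events of small probability carry few of the collisions.

\begin{lemma}\label{lem:hopf}
If $\pr(A_k)\to0$, then $\sup_{n\in\mathbb N}\E^\eta L^{A_k}_n/\E^\eta L_n\to0$ in probability.
\end{lemma}

\begin{proof}
Equip $\Omega\times\Z^d$ with the product $\mathsf m$ of $\pr$ and counting measure. Start the two walks at $0$ and $y$ at time zero, and define
\[
\mathsf Pf(\omega,y)=\E^\eta f(\tau_{X_1,1}\omega,Y_1-X_1),\qquad f_A(\omega,y)=\E^\eta L^A_1.
\]
Summing over $y$ by double stochasticity and then using stationarity, we see that $\mathsf P$ preserves $\mathsf m$-integrals and that $\int f_A\dd\mathsf m=\pr(A)$. Hopf's maximal inequality for positive contractions of $L^1$ \cite{Krengel} states that the integral of $f\in L^1$ over $E=\{\sup_n\sum_{l<n}\mathsf P^lf>0\}$ is non-negative. With $f=f_{A_k}-\eps f_\Omega$ it gives $\int_Ef_\Omega\dd\mathsf m\leq\pr(A_k)/\eps$. Now $(\omega,0)\in E$ exactly when the supremum in the statement exceeds $\eps$. Since $f_\Omega(\omega,0)>0$ almost surely, the claim follows.
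\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collisions}]
\emph{Part 1: the expectation.}
We have $\E^\eta L^A_t=\int_0^t\E^\eta[\pi_s;(X_s,s)\in A]\dd s$. By (D4), $s\pi_s$ converges in law to the bounded variable $\gamma_1(\mathsf B_1)$, whose mean is $\int\gamma_1^2=\kappa$. So, for every large constant $M$,
\[
\int_1^t\E^\eta[\pi_s;\ s\pi_s<2M]\dd s\sim\kappa\log t.
\]
Let $G$ be as in Proposition~\ref{prop:kernel}, and consider the contribution to $\E^\eta L^G_t$ from $s\pi_s\geq2M$. Split it according to the dyadic $\lambda$ with $\lambda\leq\pi_s<2\lambda$. Then $s\geq M/\lambda$, so only the $O(\log t)$ levels with $M/t\leq\lambda\leq1$ occur. If $M$ is large, the proposition applied at time $s_\lambda=M/(2\lambda)$ bounds the contribution of the level $\lambda$ by
\[
C\,\E^\eta\bigl[1\wedge(2s_\lambda\pi_{s_\lambda}/M)\bigr]\leq\frac{2C\kappa}{M}+o(1)\qquad\text{as }\lambda\to0.
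\]
Letting $M\to\infty$, we find that almost surely
\[
\limsup_{t\to\infty}\frac{\E^\eta L^G_t}{\log t}\leq\kappa\leq\liminf_{t\to\infty}\frac{\E^\eta L_t}{\log t}.
\]
Since $\pr(G)$ may be taken arbitrarily close to one, Lemma~\ref{lem:hopf} gives $\E^\eta L_t\sim\kappa\log t$ almost surely.

\emph{Part 1: the limit law.}
We use a variant of the argument of Darling and Kac \cite{DK}. As in \cite[Chapter 3]{Aaronson}, the lack of uniformity in the environment is handled by restricting to an event of high probability. Fix $a\in(0,1)$, let $b=a/(\kappa\log t)$, and put $F_t(s)=\E^\eta e^{-bL_s}$. Differentiating $e^{-b(L_t-L_s)}$ in $s$ and using the Markov property gives
\begin{equation}\label{eq:kac}
1-F_t(t)=b\,\E^\eta\int_0^tF_t(t-s)\circ\tau_{X_s,s}\dd L_s.
\end{equation}
Let $c_+$ be the essential supremum of $\limsup_tF_t(t)$, and $c_-$ the essential infimum of $\liminf_tF_t(t)$. Almost surely $b\,\E^\eta L_t\to a$ and $b\,\E^\eta[L_t-L_{t/2}]\to0$. Hence the times $s\geq t/2$ contribute $o(1)$ to \eqref{eq:kac}. For the same reason, for each $\eps>0$, the event
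\[
H_k=\{c_--\eps\leq F_t(s)\leq c_++\eps\text{ for all }t\geq k\text{ and }s\in[t/2,t]\}
\]
has probability tending to one as $k\to\infty$. Split the integral in \eqref{eq:kac} according to whether $(X_s,s)\in H_k$, and apply Lemma~\ref{lem:hopf} to the complements of these events. Letting $t\to\infty$, then $k\to\infty$ and then $\eps\to0$, we obtain
\[
1-c_+\geq ac_-\qquad\text{and}\qquad1-c_-\leq ac_+.
\]
Thus $c_+-c_-\leq a(c_+-c_-)$, which forces $c_+=c_-=1/(1+a)$. Almost surely, the Laplace transform of $L_t/(\kappa\log t)$ therefore converges to that of the exponential law at every rational $a\in(0,1)$. This implies convergence in law.

\emph{Part 2.}
With $A_s$ as in \eqref{eq:slab}, Cauchy--Schwarz gives $\E^\eta\pi_s\geq\pr^\eta(X_s\in A_s)^2/|A_s|$. So $s\,\E^\eta\pi_s\to\infty$ in probability. For each $M$, the variable $(\log t)^{-1}\int_1^t(M\wedge s\,\E^\eta\pi_s)s^{-1}\dd s$ then converges to $M$ in $L^1$, and it is a lower bound for $\E^\eta L_t/\log t$.

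\emph{Part 3.}
Let $t_k=2^k$ and $E_k=\{\pi_{t_k}\leq t_k^{1/4-d/2}\}$. By Corollary~\ref{cor:tail} and Borel--Cantelli, almost surely $E_k$ holds for all large $k$. By double stochasticity, $\pr^\eta(E_k,\ X_t=y)\leq t_k^{1/4-d/2}$ for all $y$ and all $t\geq t_k$. Since $Y$ is conditionally independent of $X$,
\[
\E^\eta\bigl[L_{t_{k+1}}-L_{t_k};\,E_k\bigr]\leq t_k^{5/4-d/2}.
\]
This is summable when $d\geq3$, so $L_\infty<\infty$ almost surely.
\end{proof}

\end{document}
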